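\documentclass[a4paper,11pt,notitlepage]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\const}{\mathrm{const}\,}

\title{On the N\'eel threshold of $SU(N)$ antiferromagnets:
Schwinger bosons, Gram matrices and norms of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We locate the boundary of the N\'eel phase of the $SU(N)$ Heisenberg
antiferromagnet with $n$ bosons per site on $\Z^d$, $d\ge2$, for large but
finite $N$. The ground state has long-range order when $n/N$ is fixed above an
explicit constant $\kappa_c$, and exponentially decaying spin correlations when
$n/N$ is fixed below it. On the square lattice $\kappa_c=0.1966\ldots$ We also
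show that the staggered magnetization converges to $(n/N-\kappa_c)_+$ as $N$ and
the volume tend to infinity in any order. This proves the prediction made by
Arovas and Auerbach and by Read and Sachdev on the basis of Schwinger boson
mean-field theory.
\end{abstract}

\section{Introduction}
\label{s1}

Let $\Lambda=(\Z/L\Z)^d$, where $d\ge2$ and $L\ge4$ is even, and put
$\sigma_x=1$ on the even sites and $\sigma_x=-1$ on the odd ones. Attach to each
site the annihilation operators $b_{x\alpha}$ of bosons of $N\ge2$ colours
$\alpha=1,\ldots,N$. With the star denoting the adjoint, define
\[
A_{xy}=\sum_\alpha b_{x\alpha}b_{y\alpha},\qquad
F_{xy}=\sum_\alpha b^*_{x\alpha}b_{y\alpha},\qquad \hat n_x=F_{xx}.
\]
The Hamiltonian of the $SU(N)$ Heisenberg antiferromagnet is the sum over edges
\begin{equation}\label{H}
H=-\frac1N\sum_{\{x,y\}}A^*_{xy}A_{xy}.
\end{equation}
It commutes with every $\hat n_x$. We consider it on the space $\HH_n$ where
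$\hat n_x=n$ for all $x$, and write $E_n$ for its lowest eigenvalue there and
$\langle\cdot\rangle$ for the normalized trace over the corresponding
eigenspace. The staggered spin matrices are
\[
S^{\alpha\beta}_x=b^*_{x\alpha}b_{x\beta}-\tfrac nN\delta_{\alpha\beta}
\quad(x\hbox{ even}),\qquad
S^{\alpha\beta}_x=b^*_{x\beta}b_{x\alpha}-\tfrac nN\delta_{\alpha\beta}
\quad(x\hbox{ odd}).
\]
The operators $\sigma_xS_x$ generate the $n$th symmetric power of $\C^N$ on one
sublattice and its conjugate on the other, and $A^*_{xy}A_{xy}=\tr S_xS_y+n^2/N$
on each edge. For $N=2$ this is the usual antiferromagnet of spin $n/2$. The
spin correlation function and the staggered magnetization $M\ge0$ are given by
\begin{equation}\label{gM}
g(x,t)=\frac1{N^2}\sum_{\alpha,\beta}
\big\langle S_x^{\beta\alpha}e^{-t(H-E_n)}S_0^{\alpha\beta}\big\rangle
\quad(t\ge0),\qquad
M^2=\frac1{|\Lambda|}\sum_xg(x,0).
\end{equation}
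One speaks of N\'eel order if $M$ stays away from zero as $L\to\infty$ with $n$
and $N$ fixed.

In 1988 Arovas and Auerbach \cite{AA} analysed (\ref{H}) by a saddle point
calculation for $N\to\infty$ at fixed $\kappa=n/N$. Their Schwinger boson
mean-field theory, developed further by Read and Sachdev \cite{RS1,RS2}, has
become one of the standard tools of quantum magnetism. Its basic prediction is
that quantum fluctuations destroy N\'eel order along a line $n\simeq\kappa_cN$,
with $\kappa_c\approx0.2$ on the square lattice. Simulations for $n=1,2,3$ agree
with this remarkably well \cite{HKT,OHLK}.

Rigorous results have been confined to regions far from this line. For $N=2$,
N\'eel order follows from the infrared bound of Dyson, Lieb and Simon
\cite{DLS}, see \cite{NP,KLS} and, for spin $1/2$ in two dimensions, the recent
work \cite{CWNSK}. The same method covers $n=1$ if $d$ is large depending on $N$
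\cite{U}. In a fixed dimension, however, its usual form requires $n$ to be of
order $N^{3/2}$. On the disordered side, exponential decay is known for $n=1$
and large $N$ \cite{BR}. For the classical $O(N)$ model the large-$N$ threshold
was confirmed long ago, by the infrared bound \cite{FSS} on one side and by
Kupiainen \cite{K} on the other. To our knowledge no such result was available
for (\ref{H}).

In this paper we prove the prediction on both sides of the line. A recurring
device is to trade the $N\times N$ spin matrices, indexed by colours, for Gram
matrices, indexed by sites. This is the Howe duality \cite{Howe} which also
underlies the colour-flavour transformation \cite{Z}. The Gram matrices become
classical as $N\to\infty$, in the sense of Berezin \cite{B} and Yaffe \cite{Y},
but this by itself controls only bounded distances. Most of the work goes into
reaching infinite distances at finite $N$.

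The results are stated in Section \ref{s2}. Section \ref{s3} collects what we
need from reflection positivity, and Section \ref{s4} identifies the limiting
Gram matrix. The ordered and the disordered phases are treated in Sections
\ref{s5} and \ref{s6}. An elementary moment inequality is left to the Appendix.

\section{Overview of the results}
\label{s2}

We first recall the mean-field quantities. Let $\int$ denote the average over
$k\in[-\pi,\pi]^d$, let $\gamma(k)=d^{-1}\sum_i\cos k_i$, and put
\begin{equation}\label{kc}
\kappa_c=\frac12\int\frac1{\sqrt{1-\gamma^2}}-\frac12 .
\end{equation}
Numerically, $\kappa_c\approx0.1966$ for $d=2$ and $\kappa_c\approx0.078$ for
$d=3$. Given $\kappa>0$, define $m$ and $\eta\in(0,1]$ by
\[
m=(\kappa-\kappa_c)_+,\qquad
\kappa+\frac12=m+\frac12\int\frac1\omega,\qquad
\omega=\sqrt{1-\eta^2\gamma^2}.
\]
Then $\eta$ is continuous and non-decreasing in $\kappa$, and $\eta<1$ exactly
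when $\kappa<\kappa_c$. Set
\begin{equation}\label{K}
K(x)=m+\frac12\int e^{ikx}\,\frac{1+\eta\gamma}{\omega},\qquad
q=K(1,0,\ldots,0),\qquad \lambda=\frac{2dq}{\eta}.
\end{equation}
Since $m(1-\eta)=0$ and odd functions of $\gamma$ have zero average, one finds,
for neighbouring sites $x\sim y$,
\begin{equation}\label{ids}
K(0)=\kappa+\frac12,\qquad
\kappa+\frac12-\eta q=\frac12\int\omega,\qquad
\sum_{z\sim x}K(y-z)=\lambda .
\end{equation}

Our first result is that mean-field theory is exact in the limit, even for the
order parameter.

\medskip\noindent
(A) \emph{Let $N\to\infty$ and $L\to\infty$, with no relation between them, and
let $n/N\to\kappa\in(0,\infty)$. Then}
\begin{equation}\label{A}
g(x,0)\to K(x)^2\quad(x\ne0),\qquad M\to(\kappa-\kappa_c)_+ .
\end{equation}

\noindent
The other two results concern finite $N$.

\medskip\noindent
(B) \emph{For every $\kappa_2>\kappa_c$ there are $N_0$, $L_0$ and $M_0>0$ such
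that}
\begin{equation}\label{B}
M\ge M_0\qquad\hbox{\emph{for all }}N\ge N_0,\quad L\ge L_0,\quad n\ge\kappa_2N.
\end{equation}
\emph{If $\kappa_2$ exceeds a constant depending only on $d$, one can take
$N_0=2$.}

\medskip\noindent
(C) \emph{For every $\kappa_1<\kappa_c$ there are $N_0$ and $L_0$ such that for
all $N\ge N_0$, $L\ge L_0$, $1\le n\le\kappa_1N$ and all $x$, $t$,}
\begin{equation}\label{C}
|g(x,t)|\le e^2n^2\exp\Big(-\frac{\max(|x|,t)}{\xi_N}\Big),\qquad
\xi_N=5\big(\lceil\log^2N\rceil+3\big)^2 .
\end{equation}

\noindent
Here and below distances are taken in the supremum norm. By (B) and (C), the
smallest $n$ with N\'eel order and the largest $n$ without it are both equal to
$\kappa_cN+o(N)$. We do not determine the nature of the transition inside this
window, and we do not address the valence bond order predicted in
\cite{RS1,RS2}. The length $\xi_N$ is presumably not optimal.

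Let us indicate how long distances are reached. Summing the infrared bound over
the $N^2-1$ spin components controls the fluctuations of a block spin in the
Hilbert--Schmidt norm, and this loses a power of $N$. We control them in the
\emph{operator} norm, where nothing is lost, see (\ref{opnorm}). The largest
eigenvalue of the spin of a fixed block, which can be read off from the Gram
matrix, therefore survives up to the size of the system.

For (C) we adapt Kupiainen's idea \cite{K} of bounding the weight of a random
walk by reflection positivity. A world line turns out to cost a factor close to
$2dq/\lambda=\eta$ per step. This estimate is available only while the line
occupies a small fraction of the bosons at each site. We therefore apply it to
many well separated portions of the line, each about $\log^2N$ steps long.

\section{Chessboard estimates and ground state energies}
\label{s3}

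Reflections in the planes that bisect edges generate a group $\mathcal G$ which
acts simply transitively on $\Lambda$. Its $2d$ orbits on edges are perfect
matchings. A \emph{decoration} $\tau$ attaches a label to every site and every
edge. A reflection cuts the torus into two halves, and we denote by $\tau^\pm$
the symmetric decorations that agree with $\tau$ on one half and on the cut
edges. Let $\tau^x$ be the $\mathcal G$-invariant decoration that agrees with
$\tau$ at $x$ and on the edges at $x$. The chessboard estimate \cite{FILS} says
that, for a function $\Phi\ge0$,
\begin{equation}\label{chess}
\Phi(\tau)^2\le\Phi(\tau^+)\Phi(\tau^-)\ \hbox{ for all $\tau$ and all cuts}
\quad\Longrightarrow\quad
\Phi(\tau)\le\prod_x\Phi(\tau^x)^{1/|\Lambda|}.
\end{equation}
We recall the argument, since edge labels are not usually included. The quotient
of $\Phi(\tau)$ by $\prod_x(\Phi(\tau^x)+\varepsilon)^{1/|\Lambda|}$ also
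satisfies the hypothesis. Maximize it over the finitely many decorations
obtained from a given one by repeated reflections. Reflections of a maximizer
are maximizers. By repeatedly doubling a slab, in one direction after another,
one reaches a $\mathcal G$-invariant maximizer, at which the quotient is at most
one. Now let $\varepsilon\to0$.

The hypothesis holds for
$\Phi=|\tr(e^{-t_jH'}O_j\cdots e^{-t_1H'}O_1e^{-t_0H'})|$ in the following
setting. The site spaces are finite-dimensional. The Hamiltonian $H'$ is a sum
of real one-site terms and of edge terms $-\sum_iT_{x,i}T_{y,i}$, where the real
matrix $T_{x,i}$ acts at $x$ and is determined by the labels of $x$ and of the
edge. Each insertion $O_i$ is a real one-site matrix, or $A_{xy}$, or
$A^*_{xy}$. The labels specify the site spaces, the one-site terms and the
insertions, together with their times and their order. Indeed, expand the
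exponentials in Dyson series in the terms on the cut edges, and write out the
colour sums of the insertions on these edges. The trace becomes
$\int\phi_+\phi_-$, with a positive measure on the times and indices and with
real traces $\phi_\pm$ over the two halves. Since $\Phi(\tau^\pm)=\int\phi_\pm^2$,
the Cauchy--Schwarz inequality applies.

Without insertions, and in the limit of zero temperature, (\ref{chess}) bounds
a ground state energy from below by an average of ground state energies. Taking
the occupation numbers as labels gives, on the whole Fock space,
\begin{equation}\label{occ}
H\ge\frac1{|\Lambda|}\sum_xE_{\hat n_x}.
\end{equation}
Next take real labels $h_x$, write $\hat n_{x1}=b^*_{x1}b_{x1}$, and add to $H$
the terms
\[
\frac1{2N}\big[(\hat n_{x1}-h_x-\hat n_{y1}+h_y)^2-(\hat n_{x1}-\hat n_{y1})^2\big]
\]
on all edges. Apart from one-site terms, this replaces the product
$\hat n_{x1}\hat n_{y1}$ in (\ref{H}) by $(\hat n_{x1}-h_x)(\hat n_{y1}-h_y)$.
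For constant $h$ it changes nothing. We thus obtain Gaussian domination
\cite{DLS,KLS} in the form
\begin{equation}\label{GD}
H-\frac1N\sum_x(-\Delta h)_x\,\hat n_{x1}+\frac1{2N}(h,-\Delta h)\ge E_n
\qquad\hbox{on }\HH_n,
\end{equation}
where $\Delta$ is the lattice Laplacian.

We shall need the differences $E_{n-1}-E_n$. Let $\langle\cdot\rangle'$ be the
ground state on $\HH_{n-1}$, and apply $A^*_{xy}$ to it to get a trial state
for (\ref{occ}). The commutation relations give
\[
-N[H,A^*_{xy}]=NA^*_{xy}+B_{xy},\qquad
B_{xy}=\sum_{z\sim x}A^*_{xz}F_{yz}+\sum_{z\sim y}A^*_{yz}F_{xz},
\]
and therefore
\begin{equation}\label{diff}
\frac{2(E_{n-1}-E_n)}{|\Lambda|}\ \ge\
1+\frac{\langle A_{xy}B_{xy}\rangle'}{N\langle A_{xy}A^*_{xy}\rangle'}\ \ge\ 1 .
\end{equation}
The last step uses the fact that $e^{-\beta H}$, and hence the ground state
projection, has non-negative entries in the occupation number basis. Finally,
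the Cauchy--Schwarz inequality shows that
\begin{equation}\label{crude}
A^*_{xy}A_{xy}\le n(n+N)\qquad\hbox{where }\hat n_x,\hat n_y\le n .
\end{equation}

\section{The Gram matrix in the limit of large $N$}
\label{s4}

Put $\psi_{x\alpha}=b_{x\alpha}$ for even $x$ and $\psi_{x\alpha}=b^*_{x\alpha}$
for odd $x$, and introduce the Gram matrix
\[
C_{xy}=\frac1{2N}\sum_\alpha(\psi^*_{x\alpha}\psi_{y\alpha}
+\psi_{y\alpha}\psi^*_{x\alpha}).
\]
Its off-diagonal entries are the operators $A/N$, $A^*/N$ and $F/N$, and
$C_{xx}=\hat n_x/N+\frac12$. Throughout this section $N,L\to\infty$ and
$n/N\to\kappa\in(0,\infty)$. Call a sequence of translation invariant states on
$\HH_n$ \emph{almost minimizing} if their energies are $E_n+o(N|\Lambda|)$. We
shall prove the following.

\medskip\noindent
\emph{Every almost minimizing sequence has a subsequence along which all mixed
moments of the $C_{xy}$ converge to those of a random matrix of the form}
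\begin{equation}\label{limit}
C_{xy}=e^{i(\theta_x-\theta_y)}K(x-y),\qquad x,y\in\Z^d .
\end{equation}

\noindent
The random phases cancel from every product $C_{x_1x_2}C_{x_2x_3}\cdots
C_{x_jx_1}$, so the averages of such products converge along the whole sequence.
In particular, (\ref{limit}) gives the first half of (\ref{A}).

We begin with the existence of a limit. Fix a polynomial in the $C_{xy}$. On the
sectors which it can reach from $\HH_n$, the norms of the $C_{xy}$ are
eventually at most $\kappa+2$, and their commutators are $O(1/N)$. Along a
subsequence, the averages thus converge to a positive functional on commuting
polynomials whose GNS representation consists of bounded operators. By the
spectral theorem, this functional is the expectation $\E$ for a random Hermitian
matrix $C$ with bounded entries and $C_{xx}=\kappa+\frac12$. The law of $C$ is
invariant under even translations, and under odd translations combined with
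complex conjugation.

If an affine function $X$ of the operators $C_{xy}$ is non-negative for all $N$,
then $\E\,X|p|^2\ge0$ for all polynomials $p$. Hence $X\ge0$ on the support of
the limiting law. Since $[\psi_{x\alpha},\psi^*_{x\alpha}]=\sigma_x$, this gives
first of all
\begin{equation}\label{pos}
C+\tfrac12\sigma\ge0,\qquad C-\tfrac12\sigma\ge0,
\end{equation}
where $\sigma$ is the diagonal matrix with entries $\sigma_x$. Next, consider
one species of bosons $a_x$ on a finite set of sites, with the Hamiltonian
\[
h(J,\zeta)=\sum_x\zeta_xa_x^*a_x-\sum_{e=\{x,y\}}
(\bar J_ea_xa_y+J_ea_x^*a_y^*).
\]
Let $-W(J,\zeta)$ be its infimum over unit vectors with finitely many particles,
and let $Q_e$ denote the limit of $A_e/N$. Summing over colours, we see that on
the support of the law, for all $J$ and $\zeta$ simultaneously,
\begin{equation}\label{lin}
2\re\sum_e\bar J_eQ_e\le\kappa\sum_x\zeta_x+W(J,\zeta).
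\end{equation}
Regard $J$ as a complex symmetric matrix. If $\zeta$ is a constant and
$\zeta\ge\|J\|$, the Takagi factorization of $J$ splits $h$ into single
oscillators, and
\begin{equation}\label{W}
W(J,\zeta)\le\tfrac12\tr\big(\zeta-\sqrt{\zeta^2-J^*J}\big).
\end{equation}

The identification of $C$ takes four steps.

\medskip\noindent
\emph{A trial state.} Take $0<\eta'<\eta$ and the Gaussian ground state of $h$
on $\Lambda$ with $J\equiv1$, $\zeta\equiv2d/\eta'$. Displace it by
$a_x\mapsto a_x+\sqrt m$. As $L\to\infty$, the mean of $a_x^*a_x$ tends to a
number $\kappa'<\kappa$, and its higher moments stay bounded. The mean of
$a_xa_y$ on an edge tends to a number $q'$, and $q'\to q$ as $\eta'\to\eta$. Put
each of the $N$ colours in this state. By the Cauchy--Schwarz inequality, the
resulting energy is at most $-dN|\Lambda|(q'^2+o(1))$.

On the other hand, $E_j\ge E_n$ for $j\le n$ by (\ref{diff}), and
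$E_j\ge-d|\Lambda|j(j+N)/N$ for all $j$ by (\ref{crude}). In our state $\hat n_x$
is a sum of $N$ independent variables, so it exceeds $n$ with probability
$o(1)$. By (\ref{occ}) the energy is therefore at least $E_n-o(N|\Lambda|)$.
Hence $\limsup E_n/(N|\Lambda|)\le-dq^2$. For an almost minimizing sequence this
means that
\begin{equation}\label{low}
\E\,s_0^2\ge q^2,\qquad\hbox{where}\quad
s_x^2=\frac1{2d}\sum_{e\ni x}|Q_e|^2 .
\end{equation}

\medskip\noindent
\emph{The moduli $|Q_e|$.} Let $B$ be a cube of even side. In (\ref{lin}) take
$J_e=Q_e$ for the edges inside $B$, and $\zeta_x=2ds_x/\eta$, where at boundary
sites $s_x$ is computed from $J$. We view $B$ as a torus with $J_e=0$ on the
added edges. Replacing a wave function by its modulus in the occupation number
basis shows that $W(J,\zeta)\le W(|J|,\zeta)$. Apply (\ref{chess}) with a cutoff
on the occupation numbers, and then remove the cutoff. This bounds
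$W(|J|,\zeta)$ by the average over $x\in B$ of $W(|J|^x,\zeta_x)$, where $|J|^x$
is the $\mathcal G$-invariant extension of the couplings at $x$.

Let $J_i,J_i'\ge0$ be the two couplings at $x$ in direction $i$. The matrix
$|J|^x$ is a Kronecker sum of $d$ chains with alternating couplings, and its
norm is at most $2ds_x\le\zeta_x$. As $B$ grows, its eigenvalue distribution
tends to the law of
\begin{equation}\label{Y}
Y=\sum_{i=1}^d\epsilon_i\,|J_i+J'_ie^{i\vartheta_i}|,
\end{equation}
with independent uniform signs $\epsilon_i$ and angles $\vartheta_i$. The
convergence is uniform for bounded couplings. If all the couplings equal $s_x$,
then $Y$ is distributed as $2ds_x\gamma$. We show in the Appendix that this case
maximizes all even moments at given $s_x$, and that the deficit in the fourth
moment is at least $\sum_{e\ni x}(|J_e|^2-s_x^2)^2$. All Taylor coefficients of
$1-\sqrt{1-u}=u/2+u^2/8+\cdots$ are positive. So (\ref{W}) and (\ref{ids}) give
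\[
\kappa\zeta_x+\frac{W(|J|^x,\zeta_x)}{|B|}
\le\frac{ds_x}{\eta}\Big(2\kappa+1-\int\omega\Big)-D_x+o(1)
=2dq\,s_x-D_x+o(1),
\]
where $D_x=(16\zeta_x^3)^{-1}\sum_{e\ni x}(|J_e|^2-s_x^2)^2$, and $D_x=0$ if
$s_x=0$. The left-hand side of (\ref{lin}) is $2d\sum_{x\in B}s_x^2$. Taking
expectations and letting $B$ grow, we get
\[
2d\,\E\,s_0^2\le2dq\,\E\,s_0-\E\,D_0 .
\]
In view of (\ref{low}) this forces $s_0=q$ and $D_0=0$. Thus $|Q_e|=q$ for all
edges, almost surely.

\medskip\noindent
\emph{The phases.} Use (\ref{lin}) again with $J=Q$ inside $B$, now with
$\zeta\equiv\lambda$. The trace of $(J^*J)^j$ is a sum over closed walks in $B$
with weights of modulus $q^{2j}$. The eight walks around a plaquette $P$ have
weights $q^4e^{\pm i\varphi_P}$, where $\varphi_P$ is the argument of the product
of the $C_{xy}$ around $P$. Bound the weights of all other walks by their moduli.
Then (\ref{lin}), (\ref{W}) and (\ref{ids}) yield
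\[
2dq^2|B|-o(|B|)\le2dq^2|B|-\frac{q^4}{2\lambda^3}\sum_{P\subset B}
(1-\cos\varphi_P).
\]
By translation invariance, all $\varphi_P$ vanish almost surely. Hence
$C_{xy}=e^{i(\theta_x-\theta_y)}\tilde C_{xy}$ for a unique matrix $\tilde C$ that
equals $q$ on all edges. This matrix inherits (\ref{pos}) and the invariance
properties of $C$.

\medskip\noindent
\emph{The remaining entries.} By Bochner's theorem,
$\re\E\,\tilde C_{xy}=\int e^{ik(x-y)}d\mu(k)$ for a finite positive measure
$\mu$. By (\ref{ids}), $\int(1-\eta\gamma)\,d\mu=\frac12\int\omega$. Let $\Gamma$
be the operator of averaging over nearest neighbours, and let $p_j$ be even real
polynomials converging to $\sqrt{1-\eta^2t^2}$ uniformly on $[-1,1]$. Fix $y$
and consider the finitely supported vectors
\[
u=(1-\eta\Gamma)\delta_y,\qquad v_j=-p_j(\Gamma)\delta_y,\qquad
w_j^\pm=u\pm\sigma v_j .
\]
As $\sigma v_j=\sigma_yv_j$, we have
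\[
\sum_\pm\big(w_j^\pm,(\tilde C\pm\tfrac12\sigma)w_j^\pm\big)
=2(u,\tilde Cu)+2(v_j,\tilde Cv_j)+2(u,v_j).
\]
The expectation of the right-hand side tends to
\[
2\int\big[(1-\eta\gamma)^2+\omega^2\big]d\mu-2\int(1-\eta\gamma)\,\omega
=4\int(1-\eta\gamma)\,d\mu-2\int\omega=0 .
\]
Both forms on the left are non-negative and have bounded diagonal entries. By
the Cauchy--Schwarz inequality, every component of
$(\tilde C\pm\frac12\sigma)w_j^\pm$ tends to zero in mean square. These two
vectors add up to $2\tilde Cu+v_j$, and so
$\tilde C(1-\eta\Gamma)=\frac12\sqrt{1-\eta^2\Gamma^2}$ almost surely.

By (\ref{K}), the matrix $K(x-y)$ satisfies the same equation. Thus
$f(y)=\tilde C_{xy}-K(x-y)$ is a bounded solution of $f=\eta\Gamma f$, and
$f(x)=0$. It follows that $f=0$, by contraction if $\eta<1$ and by Liouville's
theorem on $\Z^d$ if $\eta=1$. This proves (\ref{limit}).

\section{N\'eel order from norms of random matrices}
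\label{s5}

In this section $\nu=n+N$, and constants depend only on $d$. For a real function
$f\ne0$ on $\Lambda$ with zero sum, let $\|f\|$ be its $\ell^2$ norm and put
\[
a(f)^2=\|f\|\;(f,(-\Delta)^{-1}f)^{1/2}.
\]
Since $-\Delta\le4d$, we have $\|f\|_\infty^2\le\|f\|^2\le2\sqrt d\,a(f)^2$. We
first show that the operator $T=\sum_xf(x)\hat n_{x1}$ has Gaussian tails:
\begin{equation}\label{subg}
\langle e^T\rangle\le\exp\big(\sqrt{d/2}\;\nu\,a(f)^2\big)\qquad
\hbox{if }\|f\|_\infty\le1 .
\end{equation}

The proof combines Gaussian domination with exponential weights in the manner of
Agmon \cite{Ag}. Let $\Psi$ be a normalized ground state, and let $\phi$ be the
unit vector proportional to $e^{T/2}\Psi$. Then
$\re(\phi,e^{T/2}(H-E_n)e^{-T/2}\phi)=0$. In the occupation number basis, where
$T$ is diagonal, this reads
\[
(\phi,(H-E_n)\phi)=\sum_{i,j}(-H_{ij})\,\bar\phi_i\phi_j
\Big(\cosh\frac{T_i-T_j}2-1\Big).
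\]
The term of $-H$ on an edge $\{x,y\}$ has non-negative entries and norm at most
$\nu^2/N$, and it changes $T$ by at most $|f(x)+f(y)|$. As $\cosh t-1\le t^2$
for $|t|\le1$, the right-hand side is at most $d\nu^2\|f\|^2/N$. Now
(\ref{GD}) with $-\Delta h=tNf$ gives
\[
t\,(\phi,T\phi)\le\frac{d\nu^2}N\|f\|^2+\frac{Nt^2}2(f,(-\Delta)^{-1}f).
\]
The best $t>0$ yields $(\phi,T\phi)\le\sqrt{2d}\,\nu\,a(f)^2$. Applied to $sf$,
$0<s\le1$, this says that the derivative of $\log(\Psi,e^{sT}\Psi)$ is at most
$s\sqrt{2d}\,\nu\,a(f)^2$. Integrating over $s$ and averaging over $\Psi$ gives
(\ref{subg}).

Different components of the spin do not commute, so we pass to coherent states.
Let $(w_x)_{x\in\Lambda}$ be random vectors in $\C^N$ whose joint density is the
Husimi function of $\langle\cdot\rangle$, that is, its covariant symbol in the
sense of Berezin. The moments of $w$ and $\bar w$ are the averages of the
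corresponding anti-normally ordered products of $b$ and $b^*$. Put $z_x=w_x$ for
even $x$ and $z_x=\bar w_x$ for odd $x$, and introduce the $N\times N$ Hermitian
random matrices
\[
X_f=\sum_xf(x)\,z_xz_x^* .
\]
The symmetry of $H$ makes the law of the $z_x$ invariant under
$z_x\mapsto Uz_x$, $U\in U(N)$. For a single mode containing $j$ bosons, $|w|^2$
has the gamma distribution with parameter $j+1$. Hence, for every unit vector
$u\in\C^N$ and every $f$ with zero sum and $\|f\|_\infty\le\frac12$,
\[
\E\,e^{u^*X_fu}=\Big\langle\prod_x(1-f(x))^{-\hat n_{x1}-1}\Big\rangle
\le e^{\nu\|f\|^2}\langle e^T\rangle\le e^{\const\nu\,a(f)^2}.
\]
We have used $-\log(1-t)\le t+t^2$ for $|t|\le\frac12$.

The unit sphere of $\C^N$ has a $\frac14$-net of at most $81^N$ points, and the
operator norm $\|X_f\|$ is at most twice the maximum of $|u^*X_fu|$ over this net,
see e.g. \cite{V}. By Jensen's inequality,
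\[
\E\|X_f\|\le\frac2s\Big(\log(2\cdot81^N)+\const\nu s^2a(f)^2\Big)
\qquad\hbox{if }0<s\|f\|_\infty\le\tfrac12 .
\]
The choice $s=\sqrt{N/\nu}\,/(4\sqrt d\,a(f))$ is always allowed, and it gives
\begin{equation}\label{net}
\E\|X_f\|\le\const\sqrt{N\nu}\;a(f).
\end{equation}

Let $X_R$ be the average of $z_xz_x^*$ over a cube of side $R\le L$, so that
$X_L$ is the average over the torus. Then $X_R-X_L=X_f$, where $f$ has zero sum,
$\|f\|^2\le R^{-d}$ and $|\sum_xf(x)e^{ikx}|\le1$. Split $f$ into its parts $f_j$
with momenta $2^{-j-1}\pi<|k|\le2^{-j}\pi$, $j\ge0$. The $j$th shell contains at
most $\const2^{-jd}|\Lambda|$ momenta, and therefore
\[
a(f_j)^2\le\const2^j\|f_j\|^2\le\const2^j\min(2^{-jd},R^{-d}).
\]
Apply (\ref{net}) to each part and sum over $j$, which is possible since
$d\ge2$. The outcome is the main estimate of this section, valid for all $n$,
$N$ and $L$:
\begin{equation}\label{opnorm}
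\E\|X_R-X_L\|\le\const\sqrt{N\nu}\;R^{-(d-1)/2}.
\end{equation}

It remains to relate $X_L$ to the magnetization. Anti-normal ordering turns
$z_{x\alpha}\bar z_{x\beta}$ into $S_x^{\beta\alpha}+(\nu/N)\delta_{\alpha\beta}$.
Consequently $\E|z_0^*z_x|^2=N^2g(x,0)+\nu^2/N$ for $x\ne0$, while for $x=0$ both
sides are $O(\nu^2)$. Thus
\begin{equation}\label{MX}
N^2M^2=\E\tr X_L^2-\frac{\nu^2}N+O\Big(\frac{\nu^2}{|\Lambda|}\Big).
\end{equation}
Moreover, $X_L$ is an average of translates of $X_R$, so that by convexity
\begin{equation}\label{sandwich}
(\E\|X_L\|)^2\le\E\tr X_L^2\le\E\tr X_R^2 .
\end{equation}

Now let $N,L\to\infty$ and $n/N\to\kappa$, with $R$ fixed. The non-zero
eigenvalues of $X_R/N$ are those of the Gram matrix $R^{-d}(z_x^*z_y/N)$, with
$x,y$ in the cube. The joint moments of the $z_x^*z_y/N$ differ from those of
the operators $C_{xy}+\frac12\delta_{xy}$ by $O(1/N)$, because a commutator
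between two different bilinears merges two colour sums into one. By
(\ref{limit}) and the method of moments, the eigenvalues of this Gram matrix
converge in probability to those of
\[
K_R=R^{-d}\big(K(x-y)+\tfrac12\delta_{xy}\big),
\]
and $N^{-2}\,\E\tr X_R^2\to\tr K_R^2$. The function $K-m$ is positive definite
and vanishes at infinity. Hence $\|K_R\|\ge m$, and $\tr K_R^2\to m^2$ as
$R\to\infty$. From (\ref{opnorm})--(\ref{sandwich}) and Fatou's lemma,
\[
m-\const\sqrt{1+\kappa}\;R^{-(d-1)/2}\le\liminf M\le\limsup M\le(\tr K_R^2)^{1/2}.
\]
Letting $R\to\infty$ completes the proof of (A).

For $R=1$ we have $\E\|X_1\|=\E|z_0|^2=\nu$, and the same three formulas give
\[
\frac{N^2M^2}{\nu^2}\ge\Big(1-\const\sqrt{N/\nu}\Big)_+^2-\frac1N-
\frac{\const}{|\Lambda|}.
\]
This exceeds $\frac14$ for all $N\ge2$ once $L$ and $n/N$ are larger than some
constants. The remaining values of $n/N\ge\kappa_2$ lie in a compact interval,
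and there a failure of (\ref{B}) along a sequence $N,L\to\infty$ would contradict
(A). This proves (B).

\section{World lines and the decay of correlations}
\label{s6}

Fix $0<\kappa_1<\kappa_c$, on which constants may now depend, and put
\[
\ell=\lceil\log^2N\rceil,\qquad R=(\ell+3)^2,\qquad \delta=N^{-1/2}.
\]
Let $\mathcal D$ be any of the $2d$ orbits of $\mathcal G$ on edges. The operator
$\mathcal A=\prod_{e\in\mathcal D}A_e$ maps $\HH_j$ to $\HH_{j-1}$. We start with
two bounds that are uniform in the volume.

\medskip\noindent
\emph{There are constants $\theta<1$ and $Q_0>0$ with the following property.
If $N$ and $L$ are large and $1\le n\le\kappa_1N$, then there are $Q\ge Q_0$ and
$\lambda_*\ge\frac12$ with $2dQ\le\theta\lambda_*$ such that, for
$\max(1,n-\ell)\le j\le n$,}
\begin{equation}\label{two}
E_{j-1}-E_j\ge\lambda_*|\Lambda|,\qquad
\big\|\mathcal A\,e^{-\delta(H-E_j)}\big\|_{\HH_j}\le(NQ)^{|\Lambda|/2}.
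\end{equation}

If $n(n+N)\le(N/8d)^2$, we can take $Q=1/(8d)$ and $\lambda_*=\frac12$, by
(\ref{diff}) and (\ref{crude}). Otherwise $n/N$ lies in a compact subinterval of
$(0,\kappa_c)$. There $q$ and $\lambda$ are positive continuous functions of
$\kappa$, and $2dq/\lambda=\eta$ is bounded away from one. By compactness it is
enough to show that, as $N,L\to\infty$ and $j/N\to\kappa>0$,
\begin{equation}\label{twolim}
\liminf\frac{E_{j-1}-E_j}{|\Lambda|}\ge\lambda,\qquad
\limsup\frac1N\big\|\mathcal A\,e^{-\delta(H-E_j)}\big\|^{2/|\Lambda|}\le q .
\end{equation}
By (\ref{limit}) and (\ref{ids}), the middle expression in (\ref{diff}) tends to
\[
1+2\Big(\sum_{z\sim x}K(y-z)-\frac12\Big)=2\lambda ,
\]
which gives the first inequality.

For the second one, put $V_e=A_e^*A_e/(Nq)^2-1$ and
$V=\sum_{e\in\mathcal D}V_e$. The terms of $V$ commute and $t\le e^{t-1}$, so
that $\mathcal A^*\mathcal A\le(Nq)^{|\Lambda|}e^V$. It thus suffices to bound
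$\|e^{V/2}e^{-\delta(H-E_j)}\|$ by $e^{o(|\Lambda|)}$. The operators $V_e$ are
uniformly bounded, and so are their commutators with the edge terms of $H$. Each
edge term fails to commute with at most two terms of $V$. It follows that
$\|e^{sV/2}He^{-sV/2}-H\|=O(|\Lambda|)$ for $0\le s\le1$. Differentiating the norm
of $e^{sV/2}e^{-s\delta(H-E_j)}\phi$ with respect to $s$, we find
\[
\log\big\|e^{V/2}e^{-\delta(H-E_j)}\big\|\le
\max\mathrm{spec}\big(\tfrac12V-\delta(H-E_j)\big)+O(\delta|\Lambda|).
\]
Suppose that the largest eigenvalue on the right is positive. Its eigenvector
then has energy $E_j+O(|\Lambda|/\delta)$, so the translation averages of these
eigenvectors are almost minimizing. By (\ref{limit}), the mean of $V_e^2$,
averaged over all edges, tends to zero. Hence the mean of $V$, and with it the
eigenvalue, is $o(|\Lambda|)$. This proves (\ref{twolim}) and (\ref{two}). In
view of (\ref{crude}) we may assume that $Q\le Q_1:=1+\kappa_1$.

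\medskip\noindent
\emph{World lines.} By $U(N)$ invariance,
$g(x,t)=(1-N^{-2})\lim_{\beta\to\infty}\mathcal Z/\tr e^{-\beta H}$, where
\[
\mathcal Z=\tr\big(e^{-(\beta/2-t)H}S_x^{21}e^{-tH}S_0^{12}e^{-\beta H/2}\big)
\]
and the traces are over $\HH_n$. We use an expansion of the kind introduced in
\cite{AN}. Expand the exponentials in Dyson series on the time interval
$[-\beta/2,\beta/2]$. Each factor $N^{-1}A_e^*A_e$ is an \emph{event}. After its
two colour sums are written out, an event consists of two \emph{hops}: first
$b_{y\alpha}b_{y'\alpha}$, and then $b^*_{y\alpha'}b^*_{y'\alpha'}$. Evaluate the
trace in the occupation number basis, writing the basis vectors as creation
operators applied to the vacuum, and apply Wick's theorem. Then $\mathcal Z$
becomes a sum and integral over diagrams with non-negative weights. In a diagram
every annihilator is paired with an earlier creator of the same site and colour.
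We draw such a pair as a vertical interval in space-time and call it a
\emph{piece}. A hop is drawn as a horizontal edge joining two pieces.

Starting from the creator $b^*_{01}$ in $S_0^{12}$, follow the pieces and hops.
This traces out a line of colour $1$, which runs alternately forwards and
backwards in time. It ends at $(x,t)$ or at one of the times $\pm\beta/2$. Put
$r=\max(|x|,t)<\beta/2$ and $k=\lfloor r/5R\rfloor$. We may assume that $k\ge2$,
since otherwise (\ref{C}) is trivial.

Stop the line when it first reaches distance $r$ from the origin. Let $\pi_0$ be
the origin, and let $\pi_{i+1}$ be the last point of the stopped line within
distance $5R$ of $\pi_i$. Then $\pi_0,\ldots,\pi_{k-1}$ lie within distance
$r-5R$ of the origin and are at least $5R$ apart, and consecutive ones are
exactly $5R$ apart.

For $1\le i\le k-1$, examine up to $\ell$ successive pieces of the line,
beginning with the one that contains $\pi_i$ or immediately follows it. There
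are two possibilities.
\begin{itemize}
\item[(I)] One of these pieces is longer than $\ell+2$. The first such piece
contains in its interior an interval $\{y\}\times[s,s+\ell]$, with integer $s$,
that lies within distance $R-1$ of $\pi_i$.
\item[(II)] There are $\ell$ pieces, each of length at most $\ell+2$. They stay
far from the ends of the line, so they are delimited by $\ell+1$ hops, all within
distance $R-1$ of $\pi_i$.
\end{itemize}
We call the interval in (I), or the chain of pieces in (II), a \emph{mark}. A
mark of type II is specified by the edges $e_0,\ldots,e_\ell$ of a walk and by
times $s_0,\ldots,s_\ell$ whose increments alternate in sign. It may use both
hops of one event, in which case the two edges and the two times coincide.

Round $\pi_i$ to a nearest point $p_i$ of $\Lambda\times\Z$. There are at most
$(11R)^{(d+1)(k-1)}$ sequences $p_1,\ldots,p_{k-1}$ that can arise. For each of
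them, the $i$th mark lies within distance $R$ of $p_i$. Different marks are
therefore far from each other and from the two spin operators, and they all lie
in the time window $[-r+R,r-R]$. We bound $\mathcal Z$ by summing, over all these
sequences and marks, the weights of the diagrams that contain the marks.

\medskip\noindent
\emph{The cost of the marks.} For a mark of type II, delete the two operators of
each of its pieces. For a mark of type I, cut the interval out of its piece by
inserting $b_{y1}$ at time $s$ and $b^*_{y1}$ at time $s+\ell$. This maps the
diagrams containing the given marks injectively to diagrams of a new product of
operators. Sum over all pairings of the new product and over all unmarked
events. The total is at most $N^{-p}\mathcal Z'$, where $p$ is the number of
events used by the marks, and $\mathcal Z'$ is the trace $\mathcal Z$ with the
following additional insertions:
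\begin{itemize}
\item one operator $A_e$ or $A_e^*$ for each event of which exactly one hop is
used;
\item one operator $b_{y1}$ or $b^*_{y1}$ at each of the two ends of every mark.
\end{itemize}
The times of the $p$ events are to be integrated with respect to Lebesgue
measure.

In $\mathcal Z'$ the site $y$ carries $n-\chi(y,s)$ bosons at time $s$, where
$\chi(y,s)\le\ell$ is the number of marked intervals covering $(y,s)$. No
occupation number ever exceeds $n$, and $\mathcal Z'=0$ if one of them would
become negative. Apply (\ref{chess}) to $\mathcal Z'$. In the factor belonging to
a site $y$, all sites repeat the history of $y$. The evolution therefore takes
place in the spaces $\HH_{n-\chi(y,s)}$, an insertion $A_e$ becomes $\mathcal A$,
and a one-site insertion becomes a product over all sites. After replacing $H$
by $H-E_n$, we bound this trace by $\tr e^{-(\beta-2r)(H-E_n)}$ times the norm of
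the product of operators in the window $[-r,r]$. Note that the ratio
\[
\rho_\beta=\tr e^{-(\beta-2r)(H-E_n)}\big/\tr e^{-\beta(H-E_n)}
\]
tends to one as $\beta\to\infty$.

Let us collect the $|\Lambda|$th roots of these norms. By (\ref{two}), the
evolution contributes $\exp(-\lambda_*\int\chi(y,s)\,ds)$ for each $y$. Each spin
operator contributes at most $n$, and each end of a mark at most $\sqrt n$. By
(\ref{crude}), each $A_e$ or $A_e^*$ contributes at most $(NQ_1)^{1/2}$ at each of
its two sites. Call an event \emph{isolated} if it is used only once, not by an
end hop, and no other event of its mark lies within time $2\delta$ of it. For
such an event we combine $\mathcal A$ with the preceding time interval of length
$\delta$, or $\mathcal A^*$ with the following one. These intervals are disjoint,
and (\ref{two}) then allows us to replace $Q_1$ by $Q$.

Altogether, $N^{-p}\mathcal Z'/\tr e^{-\beta H}$ is at most $\rho_\beta n^2$ times
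a product of one factor for each mark. This factor is $ne^{-\lambda_*\ell}$ for
type I. For type II it is
\begin{equation}\label{cost}
n\,\exp\Big(-\lambda_*\sum_{i=1}^\ell|s_i-s_{i-1}|\Big)\prod_{\rm events}v,
\qquad
v=\left\{\begin{array}{ll}
Q&\hbox{if the event is isolated,}\\
1/N&\hbox{if it is used twice,}\\
Q_1&\hbox{otherwise.}
\end{array}\right.
\end{equation}

\medskip\noindent
\emph{Summation.} We distribute the product over events in (\ref{cost}) among
the hops $i=0,\ldots,\ell$. Charge hop $i$ the amount
\begin{itemize}
\item $Q$, if it uses a new event and $s_i$ is farther than $2\delta$ from all of
$s_0,\ldots,s_{i-1}$;
\item $Q(Q_1/Q)^3$, if it uses a new event and $s_i$ is within $2\delta$ of one of
these times;
\item $1/(NQ)$, if it uses an event for the second time.
\end{itemize}
The times of hops of the first kind are more than $2\delta$ apart. A hop of the
second kind can therefore spoil the isolation of at most two of them, and its
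charge pays for these two and for itself. Allowing a factor $(Q_1/Q)^2$ for the
end hops, the product of the charges thus dominates $\prod v$.

Now sum over the hops one at a time, starting from the last. Given its
predecessors, hop $i$ at a new event has $2d$ possible edges, and the sign of
$s_i-s_{i-1}$ is prescribed. There are at most $\ell$ old events. So each step
contributes at most
\[
\frac{2dQ}{\lambda_*}+2dQ\Big(\frac{Q_1}{Q}\Big)^3\,4\delta\ell+\frac{\ell}{NQ}
\ \le\ \theta':=\frac{1+\theta}2
\]
for large $N$. The choices of $e_0$, $s_0$ and the initial direction contribute
$\const R^{d+1}$. Including the choice of $p_i$, the total for one mark is at most
\[
\const n\,R^{2(d+1)}\big(\theta'^{\,\ell}+e^{-\ell/2}\big).
\]
Since $\ell\ge\log^2N$, this is less than $1/e$ for large $N$. Letting
$\beta\to\infty$, we obtain
\[
0\le g(x,t)\le n^2e^{-(k-1)}\le e^2n^2e^{-r/5R},
\]
which is (C).

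\appendix

\section{Appendix}

Here we prove the moment inequalities used in Section \ref{s4}. They are of
Khinchin type, and the use of the zeros of a Laplace transform follows Newman
\cite{N}. Let $Y=\sum_iY_i$ be the sum in (\ref{Y}), and write
\[
\rho_i^2=J_i^2+J_i'^2,\qquad \sum_{i=1}^d\rho_i^2=2ds^2,\qquad
Y_*=2s\sum_{i=1}^d\cos\vartheta_i .
\]
We claim that $\E\,Y^{2j}\le\E\,Y_*^{2j}$ for all $j$, and that
\begin{equation}\label{four}
\E\,Y_*^4-\E\,Y^4\ge\sum_{i=1}^d\big[(J_i^2-s^2)^2+(J_i'^2-s^2)^2\big].
\end{equation}

The moments of $\cos\vartheta$ are non-negative and $2J_iJ_i'\le\rho_i^2$. Hence
\[
\E\,Y_i^{2j}=\E(\rho_i^2+2J_iJ_i'\cos\vartheta)^j
\le\rho_i^{2j}\,\E(1+\cos\vartheta)^j=\E(\sqrt2\rho_i\cos\vartheta)^{2j}.
\]
The odd moments of $Y_i$ vanish. The Taylor coefficients of $\E\,e^{tY}$ are
therefore bounded by those of
\[
\prod_{i=1}^dI_0(\sqrt2\rho_it)=\prod_{l=1}^\infty\prod_{i=1}^d
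\Big(1+\frac{2\rho_i^2t^2}{j_l^2}\Big),
\]
where $I_0$ is the modified Bessel function and $\pm ij_l$ are its zeros. The
coefficients of the inner product are positive multiples of the elementary
symmetric functions of the $\rho_i^2$. By Maclaurin's inequality they are largest
when all $\rho_i^2$ equal $2s^2$, and in that case the double product is
$\E\,e^{tY_*}$. This proves the first claim.

Next, $\E\,Y_i^2=\rho_i^2$ and $\E\,Y_i^4=2\rho_i^4-J_i^4-J_i'^4$, so that
\[
\E\,Y^4=3(2ds^2)^2-\sum_i\rho_i^4-\sum_i(J_i^4+J_i'^4).
\]
When all the couplings equal $s$, the variable $Y$ has the law of $Y_*$, and the
first sum takes its smallest value. The second sum exceeds its value at equal
couplings by exactly the right-hand side of (\ref{four}). This proves
(\ref{four}).

\end{document}
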